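# Type II blowup and undecidability of global regularity for the unforced Navier–Stokes equations on a closed manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every recursively enumerable set $\mathcal S\subset\mathbb N$ we construct a closed real-analytic Riemannian manifold and divergence-free fields $v_0,v_1$ with the following property. For all large integers $m$, the solution of the unforced Navier–Stokes equations with datum $v_0+v_1/m$ is globally smooth if $m\in\mathcal S$, and blows up in finite time otherwise. The blowup is of Type II, and its power rate can be made arbitrarily large. In particular, global regularity is undecidable along one line of initial data on one manifold.

## 1. Introduction

On a closed Riemannian manifold $(M,g)$ we consider the Navier–Stokes equations with the deformation viscosity of Ebin and Marsden [EM] and no force:
$$\partial_tv+\nabla_vv+\operatorname{grad}p=2\operatorname{div}\operatorname{Def}v,\qquad \operatorname{div}v=0.\tag{NS}$$

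Tao [T1] proved blowup for an averaged Navier–Stokes equation by building a circuit of quadratic gates into the nonlinearity. He proposed to program a true fluid in the same way. In [T2] he embedded every energy-conserving quadratic ODE into the Euler equations of some closed manifold, with two aims in view: Turing universality and finite-time blowup. The difficulty of putting such a blowup circuit into the true equations is discussed in [Pa].

**Previous results on computation.** Torres de Lizaur [TdL] embedded a dense set of finite-dimensional dynamics into Euler flows. Turing complete Euler flows were constructed in [CMPP, CMP], and steady ones for the Hodge viscosity in [DGMP]. Forced Navier–Stokes flows that compute appear in [O3]. In these works the solution is globally smooth, and the undecidable question is whether a trajectory enters an open set.

**Previous results on blowup.** Smooth unforced Euler blowup in three dimensions was obtained in [O2, ABC]. OpenAI [O1] proved Type II blowup for three-dimensional Navier–Stokes *with a smooth force*; see also Lei and Ren [LR]. As reported in [LR], Alpöge and Buckmaster have announced *unforced Type I* blowup through a discretely self-similar profile. Type I means $\|v(t)\|_\infty\lesssim(T-t)^{-1/2}$, and Type II means that this bound fails.

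To my knowledge, neither unforced Type II blowup nor a fluid whose regularity is decided by its own computation was known, in any dimension or geometry. We obtain both, without using the results above.

**Theorem.** *Let $\mathcal S\subset\mathbb N$ be recursively enumerable and let $K$ be a sufficiently large integer. There exist a closed connected real-analytic Riemannian manifold $(M,g)$, analytic divergence-free fields $v_0,v_1$, a nonempty closed submanifold $\Sigma$, and numbers $T,m_0>0$ with the following property. For an integer $m\ge m_0$, let $v$ solve (NS) with $v(0)=v_0+v_1/m$.*

*(a) If $m\in\mathcal S$, then $v$ is smooth for all $t\ge0$.*

*(b) If $m\notin\mathcal S$, then $v$ is smooth on $[0,T)$ and*
$$|v(y,t)|\asymp\big(T-t+\operatorname{dist}(y,\Sigma)^2\big)^{-K}\quad\text{on }M\times[0,T).$$

Taking $\mathcal S$ empty, and then taking $\mathcal S$ to be the halting set, gives two corollaries.

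**Corollary 1.** *The unforced Navier–Stokes equations on closed manifolds have Type II singularities with arbitrarily large power rates.*

**Corollary 2.** *There are fixed $(M,g),v_0,v_1$ for which no algorithm decides, given $m$, whether the solution with datum $v_0+v_1/m$ is globally smooth.*

In a global frame, the components of $v_0,v_1$ are elementary functions whose parameters may be taken rational. So $\mathcal S$ is not hidden in a real constant. Any other positive viscosity follows by scaling. The manifold has very large dimension and a specially designed metric. We claim nothing about flat space or the Hodge viscosity.

**The mechanism.** Curvature lets us prescribe a symmetric zeroth-order term in the viscosity. Combined with the Euler nonlinearity of a solvable group, this provides amplifiers, powered by one large velocity component $\Phi$.

A feedback loop built from these amplifiers makes the fluid over a base torus $\mathbb T^n$ perform a tiny fast oscillation. The pressure does work against the oscillation and so concentrates $\Phi$, which powers the same circuit at smaller scales. For large $n$, the nonlocal part of the pressure is a small perturbation of the loop.

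During the collapse, a low-power controller searches for a solution of a Diophantine equation. If it finds one, it stops the oscillation.

The rotor gates and the delayed switch are modelled on [T1]. The geometry uses ideas of Arnold [Ar] and the cat-map metric of [AZRS]. The coordinates in §5 are a variant of Constantin's diffusive Lagrangian map [Co]. Searching for integer solutions with oscillating real functions goes back to Richardson [Ri].

## 2. From circuits to manifolds

Let $\mathbb T^n=(\mathbb R/2\pi\varepsilon\mathbb Z)^n$. Let $V$ be a Euclidean space with an orthonormal basis, and let $M_\alpha$ be finitely many commuting trace-free matrices on $V$. Our unknown $v$ on $\mathbb T^n$ consists of scalar *generators* $v_\alpha$ and a $V$-valued part $v_V$. One generator is called $\Phi$. Two disjoint $\mathbb R^n$-blocks of $v_V$ are called $u$ and $z_1$, with inclusions $e_u,e_{z_1}$. Assume:

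* **(H1)** $M_\alpha v_V$ does not depend on $u$. Its $u$-block is $z_1$ for the generator $\Phi$, and zero for the other generators.
* **(H2)** Some lattice in $V$, whose $u$-projection is $2\pi\varepsilon\mathbb Z^n$, is preserved by each $\exp(T_\alpha M_\alpha^{\mathsf T})$, for suitable $T_\alpha>0$.

Write $H=\partial_t-\Delta$ and $D=H+u\cdot\nabla$. Given an analytic symmetric matrix $L(x)$, consider
$$\begin{aligned}
Dv_\alpha&=-v_V\cdot M_\alpha v_V+(Lv)_\alpha-\lambda v_\alpha+\delta_{\alpha\Phi}\operatorname{div}z_1,\\
Dv_V&=\textstyle\sum_\alpha v_\alpha M_\alpha v_V+(Lv)_V-\lambda v_V-e_u\nabla p-e_{z_1}\nabla\Phi,\qquad\operatorname{div}u=0.
\end{aligned}\tag{2.1}$$
This semilinear parabolic system has unique local smooth solutions, which continue as long as they are bounded.

**Proposition 2.1.** *Let $\lambda$ be large, depending only on the $M_\alpha$ and $\sup|L|$. There are a closed connected analytic manifold $(M,g)$, a Riemannian submersion $x:M\to\mathbb T^n$, and analytic orthonormal fields $e_A$ such that $\sum v_A(x,t)e_A$ solves (NS) whenever $v$ solves (2.1).*

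*Proof.* On the space of $((s_\alpha),y)$ with $y\in V$, take the orthonormal coframe
$$e^\alpha=ds_\alpha,\qquad(e^a)=\exp\big(-\textstyle\sum s_\alpha M_\alpha^{\mathsf T}\big)dy.$$
It is invariant under lattice translations of $y$, and under the maps $s_\alpha\mapsto s_\alpha+T_\alpha$, $y\mapsto\exp(T_\alpha M_\alpha^{\mathsf T})y$. Let $(M_0,g_0)$ be the compact quotient. By (H1), the $u$-coordinates of $y$ define a map $x:M_0\to\mathbb T^n$ with $dx_i=e^{u_i}$. The dual frame is divergence-free. Its only nonzero brackets are $[e_\alpha,e_b]=\sum_a(M_\alpha)_{ba}e_a$.

For $v=\sum v_A(x)e_A$ we have $\operatorname{div}v=\operatorname{div}u$ and
$$(\nabla_vv)^\flat=\textstyle\sum(u\cdot\nabla v_A)e^A+\sum v_A\,\iota_v\,de^A.$$
This gives the quadratic terms in (2.1).

On divergence-free fields, $2\operatorname{div}\operatorname{Def}=-\nabla^*\nabla+\operatorname{Ric}$. Applied to $v$ it gives
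$$\textstyle\sum(\Delta v_A)e_A+2\sum\partial_iv_A\nabla_{e_{u_i}}e_A+L_0v.$$
Here $L_0$ is a constant matrix independent of $\varepsilon$, and it is symmetric because the operator is self-adjoint. The only bracket involving $e_{u_i}$ is $[e_\Phi,e_{u_i}]=e_{z_{1,i}}$. By Koszul's formula, the middle term is therefore $(\operatorname{div}z_1)e_\Phi-e_{z_1}\nabla\Phi$.

It remains to replace $L_0$ by $L-\lambda$. The tensor $\lambda+L_0-L$ is an analytic Riemannian metric on $M_0$. Every analytic metric on a closed manifold is induced by an analytic Euclidean embedding [N, GJ]. So this tensor equals $4\sum df_i^2$ for finitely many analytic functions $f_i$. On the product $M$ of $M_0$ with a torus, set
$$g=g_0+\textstyle\sum\big(e^{2f_i}d\phi_i^2+e^{-2f_i}d\tilde\phi_i^2\big).$$
The slices $M_0$ are totally geodesic. The fibre volume is constant, so the Hodge Laplacian $\Delta_H$ commutes with pullback from $M_0$. The Ricci tensor has no mixed components, and on $TM_0$ it equals $\operatorname{Ric}_0-2\sum df_i^2$, since the Hessians of $\pm f_i$ cancel. As $2\operatorname{div}\operatorname{Def}=-\Delta_H+2\operatorname{Ric}$, the viscous term changes by exactly $L-\lambda-L_0$. ∎

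## 3. Parameters and scales

### 3.1. Order of choices

By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], there is an integer polynomial $\mathcal P$ in $d$ variables such that $m\in\mathcal S$ if and only if $\mathcal P(\nu)=0$ for some $\nu\in\mathbb Z_{\ge0}^d$ with $\nu_1=m$. Call such a $\nu$ a *witness*. Fix an even $a\ge\deg\mathcal P+4$ and put
$$\sigma=30,\qquad q=2\sigma+3,\qquad q_i=i(2a+8)\quad(1\le i\le d),\qquad q_0=q_d+3a+12,$$
$$b=q_d+a+4,\qquad j=300q+2b+2q_0,\qquad N=10jq.$$
Exponents written $O(1)$, and the exponents $C_1,C_2,B$ below, depend only on $\mathcal P$. Finitely many occur, and $K$ is taken much larger than all of them. Put
$$k=K-1,\qquad J=2K,\qquad E=2K+2j.$$

We then choose, in order: a constant $\Lambda$, the circuit, $n$ large, $\lambda$ large, $\varepsilon$ small, and a number $\varkappa$ large. We assume $m\ge m_0=\varepsilon^{-2K}$.

Constants written $C_0$ are independent of $n,\lambda,\varepsilon,\varkappa,m$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $n,\lambda$, but not on $\varepsilon,\varkappa,m$.

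### 3.2. Weights

We start at time $-T$, where $T=\varepsilon^2/n^2$. Define
$$\tau=-e^{-\lambda t}\sinh t,\qquad h=\frac{\varepsilon^2}{2n}\sum_i\big(1-\cos(x_i/\varepsilon)\big),\qquad\hat x_i=\varepsilon\sin(x_i/\varepsilon).$$
Then $\tau'=-1+O(T)$ for $|t|\le2T$, and
$$\nabla h=\hat x/2n,\qquad|\nabla h|^2\le h/n,\qquad\Delta h=\tfrac12-h/\varepsilon^2.$$

If $m\notin\mathcal S$, put $t_1=t_2=0$ and $I=[-T,0)$. If $m\in\mathcal S$, let $m_*$ be the least value of $\max_i\nu_i$ over all witnesses, and define $t_1<t_2<0$ by
$$1/\tau(t_1)=m_*-\tfrac12,\qquad1/\tau(t_2)=m_*+1.$$
In this case put $I=[-T,t_3]$, where $t_3\in[T,2T]$ comes from Lemma 4.2. The times $t_1,t_2$ enter only the analysis, not the circuit. On $I$ set
$$\rho=\begin{cases}h+\tau,&t\le t_1,\\h+\tau(t_1)+(t-t_1)/8,&t\ge t_1,\end{cases}$$
$$\theta=\tau/\rho,\qquad\kappa=\rho^{-k},\qquad w=\big(1+\rho^{-3}(t-t_2)_+\big)^{-q}.$$
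We have $|\theta|\le10$, $\rho^{2q}\lesssim w\le1$ and $t_2-t_1\lesssim\rho^2$. Also $\rho\le2\varepsilon^2$, so *any positive power of $\rho$ absorbs the constants in $\lesssim$*. At $t=-T$ and $t=t_3$ we have $\rho\asymp\varepsilon^2$.

Let $Q=\nabla\Delta^{-1}\operatorname{div}$, where $\Delta^{-1}$ acts on the mean-zero part.

**Lemma 3.1.** *Let $1\le\gamma\le3K$.*

1. *$H\rho^{-\gamma}\le2\gamma\rho^{-\gamma-1}$. The function $\rho_\gamma=e^{\gamma(t+T)/\varepsilon^2}\rho^{-\gamma}\le2\rho^{-\gamma}$ satisfies $H\rho_\gamma\ge\frac\gamma4\rho^{-\gamma-1}$.*
2. *If $|Hf|\le\rho^{-\gamma-1}$ and $f$ vanishes initially, then $|f|+\rho^{1/2}|\nabla f|\le C_0\rho^{-\gamma}$.*
3. *If $\gamma\ge K$ and $|f|\le\rho^{-\gamma-1/2}w$, then $|\nabla\Delta^{-1}f|\le C_0\rho^{-\gamma}w$.*
4. *If $\gamma\ge K$, $|f|\lesssim\rho^{-\gamma}w$ and $|\nabla f|\lesssim\rho^{-C}$, then $|Qf|\lesssim\rho^{-\gamma}w\log(1/\rho)$.*

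*Proof.* Part 1 follows from
$$H\rho^{-\gamma}=\gamma\rho^{-\gamma-1}\big(\Delta h-\partial_t\rho-(\gamma+1)|\nabla h|^2/\rho\big).$$
In the same way, at fixed $t$, the function $e^{\gamma s/\varepsilon^2}(\rho+s/4)^{-\gamma}$ is a supersolution of $\partial_s-\Delta$. Hence, for $0\le\gamma\le10K$,
$$e^{s\Delta}\rho^{-\gamma}\le C_0\big(\rho+\min(s,\varepsilon^2)\big)^{-\gamma},\qquad e^{s\Delta}\rho^\gamma\lesssim(\rho+s)^\gamma.\tag{3.1}$$
The second bound holds because $\sqrt h$ is Lipschitz.

The heat kernel is a product of circle kernels $k_s$. Under this product measure, the logarithmic derivatives of the factors are independent and have mean zero. Their variance $\int(k_s')^2/k_s$ is at most $1/2s$, by periodizing the Gaussian. For $s\ge\varepsilon^2$ it is at most $C_0\varepsilon^{-2}e^{-2s/\varepsilon^2}$, by Fourier series. Cauchy–Schwarz, applied to each directional derivative, gives the dimension-free bound
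$$|\nabla e^{s\Delta}f|^2\le C_0s^{-1}e^{-s/\varepsilon^2}e^{s\Delta}|f|^2.\tag{3.2}$$

Part 2 follows from Duhamel's formula, since $\rho(t-s)+s\ge(\rho(t)+s)/2$. For parts 3 and 4, the inequality
$$w(y,t)\le w(x,t)\big(1+(\rho(y,t)/\rho(x,t))^{3q}\big)$$
reduces matters to pure powers of $\rho$. Part 3 then follows by integrating (3.2) over $s>0$. For part 4, split the Calderón–Zygmund integral at distances $\rho^{C'}$ and $\sqrt\rho$, with $C'$ large. Use the gradient bound in the inner region. The middle region gives the logarithm, and the outer region is controlled because $n>6K$. ∎

**Lemma 3.2.** *Let $P=\frac12\theta^{4j+1-q}\rho^{-2K-1}$ for $t\le t_1$, and $P=0$ afterwards. Let*
$$H\bar\Phi=P/\bar\Phi,\qquad H\bar\Psi=\bar\Phi,\qquad(\bar\Phi,\bar\Psi)|_{t=-T}=(\rho^{-K},\rho^{-k}).$$
*There is $\Lambda=\Lambda(K,j)$ such that $\rho^K\bar\Phi$ and $\rho^k\bar\Psi$ lie in $[2/\Lambda,\Lambda/2]$. Moreover $|\nabla\log\bar\Phi|+|\nabla\log\bar\Psi|\le C_0(n\rho)^{-1/2}$.*

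*Proof.* The functions $\rho_K,\rho_k$ are upper barriers. For $t\le t_1$, the function $f=\delta\rho^{-K}(1+12K\theta)$ satisfies
$$Hf\le\delta\rho^{-K-1}\big(-4K+24K(K+1)\theta\big).$$
This is negative for small $\theta$. For the remaining $\theta$ it is at most $P/f$, if $\delta$ is small. So $f$ is a lower barrier. After $t_1$, use $\delta(h+\tau(t_1)+t-t_1)^{-K}$. A small multiple of $\rho^{-k}$ is then a lower barrier for $\bar\Psi$.

Finally, $(H+P/\bar\Phi^2)\nabla\bar\Phi=\nabla P/\bar\Phi$ and $|\nabla P|\le C_0(n\rho)^{-1/2}P$. The gradient bounds follow from the maximum principle and Lemma 3.1(1). ∎

### 3.3. The oscillation to be imposed

Put $\rho_0=\tau+h$ and $A_0=2j+2k-\sigma$. The field $\mathcal Z[f]=\frac1n\big(e_1\operatorname{div}(f\hat x)-\partial_1(f\hat x)\big)$ is divergence-free for every $f$. Define
$$p_1=\hat x_1\tau^{2j}\rho_0^{-A_0},\qquad p_2=\tau p_1/\rho_0,\qquad F_l=\nabla p_l,$$
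$$\psi=\tau^{2j}\rho_0^{\sigma-2j},\qquad\Xi_1=-A_0\mathcal Z[\psi],\qquad\Xi_2=-(A_0+1)\mathcal Z[\tau\psi/\rho_0].$$
For $c\in\mathbb C$ write $\Xi[c]=(\operatorname{Re}c)\Xi_1+(\operatorname{Im}c)\Xi_2$, and likewise $F[c]$ and $p[c]$.

For $t\le t_1$, the quantities $|\Xi_l|$, $|F_l|$, $|p_l|$ are $O(\theta^{2j})$ times $\rho^\sigma$, $\rho^{\sigma-2k}$, $\rho^{\sigma-2k+1/2}$ respectively. Furthermore
$$\big|F_2\cdot\Xi_1-F_1\cdot\Xi_2-\theta^{4j+1}\rho^{2\sigma-2k}\big|\le C_0n^{-1}\theta^{4j}\rho^{2\sigma-2k}.\tag{3.3}$$
To see this, note that $|\hat x||\nabla h|\le2h$. So both fields $\mathcal Z[f]$ above equal $fe_1$ up to relative error $C_0(1/n+h/\varepsilon^2)$. Next,
$$(A_0+1)\theta\,\partial_1p_1-A_0\,\partial_1p_2=\theta^{2j+1}\rho^{\sigma-2k}\cos(x_1/\varepsilon).$$
Finally $1-\cos(x_1/\varepsilon)\le2nh/\varepsilon^2$ and $\theta h\le2T$.

## 4. The circuit

### 4.1. Variables, links and paths

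The generators are $\Phi,\Psi,\zeta_1$ and the *multipliers*. The multipliers are $\tau,\tau_2,\tau_3$ and the real components of two vectors $\mathbf s,\mathbf r$. The components of $v_V$ are:

* $\xi,u,z_1,\dots,z_J\in\mathbb R^n$;
* scalars $\tau_1,\Phi',\zeta,\zeta_2,\zeta_3$;
* finitely many *nodes*, each scalar or $\mathbb R^n$-valued;
* mirror copies of the nodes and of $\zeta_3$.

The matrix $M_\Psi$ is $-1$ on nodes and $+1$ on their mirrors. The matrix $M_{\zeta_1}$ is $+1$ on $\zeta_3$ and $-1$ on its mirror. The nilpotent matrix $M_\Phi$ contributes $\Phi z_1$ to $Du$, $\Phi z_{i+1}$ to $Dz_i$ for $i<J$, and $\Phi\zeta$ to $D\Phi'$. It also acts as a Jordan shift on certain blocks of nodes. Each multiplier acts as a rotation generator on certain pairs of nodes.

All these blocks and pairs are disjoint, and the actions are repeated on the mirrors. All other entries vanish. So the matrices commute and satisfy (H1).

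For (H2), take a lattice in $\mathbb R^2$ preserved by some $\operatorname{diag}(e^s,e^{-s})$ with $s>0$. It is obtained by diagonalizing a hyperbolic element of $SL_2(\mathbb Z)$. Use it for each coordinate paired with its mirror, and use $2\pi\varepsilon\mathbb Z$ for all other coordinates. Rotations have period $2\pi$, and a factorial serves as $T_\Phi$. The mirrors start at zero and stay zero.

A *link* $f\to f'$ with coefficient $\mathfrak m(x)$ is a symmetric pair of entries of $L$. It adds $\mathfrak mf$ to $Df'$, and it adds the *reverse term* $\mathfrak mf'$ to $Df$. We link $\Phi\to\Psi$, $u\to\xi$, $\mathbf r\to\mathbf s$ and $\zeta_2\to\zeta$ with coefficient $1$. We link $\tau_1\to\tau$ and $\zeta_1\to\zeta$ with coefficient $-1$.

Rotation generators are skew, so a multiplier feels no quadratic back-reaction. We may therefore take the exact, spatially constant solutions
$$\tau=-e^{-\lambda t}\sinh t,\quad\tau_1=e^{-\lambda t}\cosh t,\quad\tau_2=e^{-\lambda t},\quad\tau_3=e^{-\lambda t}/m.$$

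A *path* with input $f$ is a sequence of nodes with principal equations
$$Dy_1=-\Psi y_1+\mathfrak mf,\qquad Dy_{i+1}=-\Psi y_{i+1}+g_iy_i\quad(i<l).$$
Its output $y_l$ is linked to a target variable with coefficient $1$. The list $(g_i)$ consists of $e$ multipliers, each followed by a $1$, then further $1$'s, and finally $r\ge1$ copies of $\Phi$. These steps are realized by rotation pairs, links and one Jordan block. A rotation pair also adds $-g_iy_{i+1}$ to $Dy_i$, which we count among the reverse terms.

The *ideal values* of the nodes are those that make the displayed right sides vanish. The ideal output is $\mathfrak mf\,\Phi^r\Psi^{-l}$ times the product of the multipliers, and any $l\ge r+2e+1$ is possible. Consequently, any finite list of monomials in $\Phi^{\pm1},\Psi^{\pm1}$ and the multipliers can be realized by paths, after all are multiplied by one sufficiently high power $\Gamma$ of $\Phi^k/\Psi^K$.

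Put $\varpi=\Psi/\Phi$ and $\Theta=\rho_0/\varpi$. When $\Phi\asymp\rho^{-K}$ and $\Psi\asymp\rho^{-k}$, we have $\Gamma\asymp1$, $\varpi\asymp\rho$ and $|\Theta|\lesssim1$. For $t\le t_2$ we also have $\Theta\asymp1$.

### 4.2. The controller

The state $\mathbf s$ consists of complex variables $c,\chi,o_0,\dots,o_d,Z_1,\dots,Z_d$. Define
$$R=\frac{\tau}{\tau^2+\varpi^{3j}},\quad\hat o_i=\frac{o_i^2}{|o_i|^2+\varpi^{3j}},\quad\eta_i=R\,\frac{1+\operatorname{Re}\hat o_i}2,\quad\hat c=\frac c{\Theta^E+\varpi^4},$$
$$\Pi=(\eta_1\tau_3/\tau_2-1)^2+\mathcal P(\eta_1,\dots,\eta_d)^2,\qquad\mathcal G_1=\frac1{(\tau/\varpi)^j+\varpi^4},$$
$$\mathcal G_2=\frac{R^b\,\tau^{3b}}{\tau^{3b}+\Pi^b+\varpi^{3j}}\prod_{i=1}^d\frac{|Z_i|^{2b}}{|Z_i|^{2b}+\tau^b+\varpi^{3j}}.$$
We want $D\mathbf s$ to be close to the vector $\mathcal R$ with components
$$\begin{aligned}
\mathcal R_c&=(\mathrm iR^q-\mathcal G_1-\mathcal G_2)c,&\mathcal R_\chi&=\mathrm iR^q\chi-\varpi^{-10}(\chi-\hat c),\\
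\mathcal R_{o_i}&=\mathrm iR^{q_i}o_i,&\mathcal R_{Z_i}&=R^{q_0}\Big((2\mathrm i\eta_i-\tau^a)Z_i+\frac{\tau^a}{1-(1-\tau^2)\hat o_0}\Big).
\end{aligned}\tag{4.1}$$
Here $c$ drives the pump and $\chi$ is a filtered copy of it. The point $\eta$ scans the cube $[0,1/\tau]^d$, and $Z_i$ resonates when $\eta_i$ is near an integer. The damping $\mathcal G_2$ detects witnesses.

When $|\mathbf s|\le\rho^{-C_1}$, every denominator has modulus $\gtrsim\rho^{O(1)}$. So $\mathcal R=\mathfrak b/\mathfrak a$ with $\mathfrak a\gtrsim\rho^{O(1)}$. Here $\mathfrak a,\mathfrak b$ are polynomials in $\mathbf s,\tau_2,\tau_3,\tau/\varpi,h/\varpi,\varpi^{\pm1}$, whose degrees in $\mathbf s$ and $\varpi^{\pm1}$ are independent of $K$. We install scalar paths with input $\Psi$, target $\mathbf r$ and total ideal output
$$-\Gamma\varpi^{-B}(\mathfrak a\mathbf r-\mathfrak b).\tag{4.2}$$
Powers of $h$ go into the coefficients $\mathfrak m$. Let $\mathbf y$ denote the nodes of these paths, and $\mathbf y^*$ their ideal values.

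### 4.3. The feedback loop

Put $x_0=\xi$, $x_1=u/\Psi$ and $x_{i+1}=\Phi^iz_i/\Psi^{i+1}$; this notation is used only in this subsection. We install $\mathbb R^n$-valued paths of three kinds.

* *Feedback paths* run from $\xi,u,z_1,\dots,z_J$ to $z_J$. Their total ideal output is $-\Gamma\Psi^{J+2}\Phi^{-J}\sum_{i=0}^{J+1}\beta_ix_i$.
* *Command paths* run from $\chi$ to $z_J$. Their total ideal output is $\Gamma\Psi^{J+2}\Phi^{-J}\Theta^E\big(\beta_0\Xi[\chi]+\beta_2\Psi^{-2}F[\chi]\big)$.
* One *leak path* runs from $\xi$ to $\xi$. Its ideal output is $-\mu\xi$, where $\mu=\Gamma\varpi^{-12}$.

The commands are realizable because $\rho_0^E\Xi_l$ and $\rho_0^EF_l$ are polynomials in $\tau$. Each coefficient $\mathfrak m(x)$ has the order $o$ dictated by homogeneity, in the sense that $|\nabla^i\mathfrak m|\lesssim\rho^{o-i/2}$. The number and lengths of the paths do not depend on $n$.

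We assign *nominal sizes* as follows.

| $\Phi$ | $\Psi$ | $\tau$ | $\mathfrak m$ | $\xi$ | $u$ | $z_i$ | input $\chi$ |
|---|---|---|---|---|---|---|---|
| $\rho^{-K}$ | $\rho^{-k}$ | $\rho$ | $\rho^o$ | $\rho^\sigma$ | $\rho^{\sigma-k}$ | $\rho^{\sigma-k+i}$ | $1$ |

The multipliers other than $\tau$ get a fixed upper bound $\rho^{-O(1)}$. A node gets the nominal size of its ideal value. Along a path, the nominal size starts at most at $1$, decreases, and then increases up to the output. So every node has nominal size at most $\rho^{-O(1)}$. For the feedback and command outputs this is why we chose $J=2K$: their nominal size is $\rho^{\sigma+2}$. Let $S$ be the diagonal matrix of nominal sizes, and put $|Y|_*=|S^{-1}Y|$.

Let $W$ consist of $\xi,u,z_1,\dots,z_J$ and the $\mathbb R^n$-valued nodes. Its exact equation is
$$DW=AW+A'W+\mathbf f[\chi]-e_u\nabla p-e_{z_1}\nabla\Phi.\tag{4.3}$$
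Here $\mathbf f[\chi]$ is the command input, and $|\mathbf f[\chi]|_*\lesssim\kappa|\chi|$. The matrix $A'$ contains $-\lambda$, the reverse terms and the leak output, and $|S^{-1}A'S|\lesssim\rho^{-12}$. The matrix $A$ contains the principal terms. It acts identically on all $n$ components, and $\kappa^{-1}S^{-1}AS$ is a smooth function of $(\rho^K\Phi,\rho^k\Psi,\theta)$ that does not depend on $n$.

Let $A^\circ$ be $A$ with the rows and columns of $\xi$ and $u$ deleted. A matrix is *Hurwitz* if all its eigenvalues have negative real part.

**Lemma 4.1.** *The $\beta_i>0$ can be chosen so that $A$ and $A^\circ$ are Hurwitz whenever $\rho^K\Phi,\rho^k\Psi\in[1/\Lambda,\Lambda]$.*

*Proof.* The command and leak nodes enter triangularly, with eigenvalue $-\Psi$. Let $l_i$ be the length of the $i$th feedback path. Put
$$f_{J+2}=1,\qquad f_i(s)=sf_{i+1}(s)+\Gamma\beta_i(1+s)^{-l_i}.$$
An eigenvalue $s\Psi$ of $A$ with $\operatorname{Re}s\ge0$ gives a zero of $f_0$. One of $A^\circ$ gives a zero of $f_2$.

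Suppose that $f_{i+1}(0)>0$ and that $|f_{i+1}|$ is bounded below on $\operatorname{Re}s\ge0$, uniformly on the compact range of $\Gamma$. A zero of $f_i$ in this half-plane has $|s|=O(\beta_i)$. Hence $s=-\Gamma\beta_i/f_{i+1}(0)+O(\beta_i^2)$, which is impossible for small $\beta_i$. Since $f_i\to\infty$ at infinity, $f_i$ inherits the hypothesis. Choose $\beta_{J+1},\dots,\beta_0$ in turn. ∎

For $t\le t_1$ and $c\in\mathbb C$, let $W^*[c]$ have components $\xi=\Xi[c]$, $z_1=F[c]/\Phi$ and $u=z_2=\dots=z_J=0$. Give its nodes their ideal values for the input $\chi=\Theta^{-E}c$. Then
$$AW^*[c]+\mathbf f[\Theta^{-E}c]=e_uF[c].\tag{4.4}$$

### 4.4. The switch

The variables $\zeta,\zeta_1,\zeta_2,\zeta_3$ are spatially constant and solve the closed system
$$\zeta'=\zeta_2-\zeta_1-\lambda\zeta,\quad\zeta_1'=-\zeta_3^2-\zeta-\lambda\zeta_1,\quad\zeta_2'=\zeta-\lambda\zeta_2,\quad\zeta_3'=(\zeta_1-\lambda)\zeta_3.$$
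Its energy decreases, so its solutions are global. Start with $\zeta=0$ and $\zeta_1=\zeta_2=\varkappa$.

**Lemma 4.2.** *For large $\varkappa$ one can choose $\zeta_3(-T)$ and $t_3\in[T,2T]$ with two properties. First, $0\le\zeta\le1$ on $[-T,t_3]$. Second, $s\mapsto\exp\big(\mathrm i\int_{t_3}^{t_3+s}\zeta\big)$ tends to $0$ weak-$*$ in $L^\infty(0,\infty)$ as $\varkappa\to\infty$.*

*Proof.* The difference $\delta=\zeta_2-\zeta_1$ satisfies $\delta'=\zeta_3^2+2\zeta-\lambda\delta$, and $\zeta_1=\varkappa e^{-\lambda(t+T)}-\delta/2$. So $e^{\lambda t}\delta$ and $e^{\lambda t}\zeta$ increase, and $\delta\asymp\int_{-T}^t\zeta_3^2$ on bounded intervals. As long as $\delta$ stays bounded, $\zeta_3$ grows at an exponential rate $\gtrsim\varkappa$.

Define $t_3$ by $e^{\lambda(t_3+T)}\zeta(t_3)=1$. For the seed $\zeta_3(-T)=1$ and large $\varkappa$, this growth forces $t_3<0$. For the seed $0$ the threshold is never reached. By continuity, an open set of seeds gives $t_3\in(T,2T)$.

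For these seeds, $\int_{-T}^{t_3}\zeta_3^2$ is bounded below independently of $\varkappa$. The same growth argument then gives $\delta(t_3+s)\to\infty$, and hence $\zeta(t_3+s)\to\infty$, for each $s>0$. Since $e^{\lambda t}\zeta$ is monotone, integration by parts gives the weak convergence. ∎

### 4.5. Initial data

At $t=-T$ take
$$\Phi=\rho^{-K},\quad\Psi=\rho^{-k},\quad\Phi'=Z_i=0,\quad c=\chi=o_i=1,\quad\mathbf r=\mathcal R,$$
$$W=W^*[1]+\tau^{-q}A^{-1}W^*[\mathrm i].$$
The $\xi$-row of $A$ shows that $u=\tau^{-q}\Xi_2$, which is divergence-free. Give $\mathbf y$ the ideal values computed with $\tau_3=0$. Then $|\mathbf y-\mathbf y^*|_*\lesssim1/m\lesssim\rho^K$. Since $\mathcal G_2=0$ initially, only the component $\tau_3$ depends on $m$. The datum therefore has the form $v_0+v_1/m$, and it is analytic.

Each spatial derivative of the initial $W$ costs $O(\rho^{-1/2})$. By (4.3), (4.4) and Lemma 3.1(4),
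$$|\partial_tW-\tau^{-q}W^*[\mathrm i]|_*\lesssim\rho^{1-q}\qquad\text{at }t=-T.\tag{4.5}$$

## 5. The bootstrap

**Proposition 5.1.** *The solution exists on $I$ and satisfies*
$$\rho^K\Phi,\ \rho^k\Psi\in[1/\Lambda,\Lambda],\quad|\nabla\log\Phi|+|\nabla\log\Psi|\le n^{-1/4}\rho^{-1/2},\quad|\Phi'|\le\rho^{-K},\tag{B1}$$
$$|W|_*\le\rho^{-1/8}w,\quad|\nabla W|_*\le\rho^{-12}w,\quad|\nabla^2W|_*\le\rho^{-14}w,\quad|\partial_tW|_*\le\rho^{-q-1/8}w,\tag{B2}$$
$$|\mathbf s|\le\rho^{-C_1},\quad|\mathbf r-\mathcal R|\le\rho^N,\quad|\mathbf y-\mathbf y^*|_*\le\rho^{k/4}.\tag{B3}$$

These inequalities hold strictly at $-T$, and they bound the solution on compact subintervals of $I$. So it suffices to assume them on a compact initial subinterval and improve them strictly. We improve (B3) in §6, (B2) in §7 and (B1) in §8. This section collects consequences and tools.

### 5.1. First consequences

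Let $X=x-\xi$. Then $DX=u-D\xi=-(A'W)_\xi$, and so
$$|\xi|+|\nabla\xi|+|\nabla^2\xi|+|DX|\lesssim\rho^{16}w.$$
Thus $X(\cdot,t)$ is a diffeomorphism, and all weights at $x$ and at $X$ agree up to a factor $1+O(\rho)$. In the coordinates $(X,t)$,
$$D=\partial_t-(\nabla X^i\cdot\nabla X^l)\partial_i\partial_l+DX\cdot\nabla=H+O(\rho^{16})\nabla^2+O(\rho^{16})\nabla.\tag{5.1}$$
The large drift has disappeared. In particular, the barriers $\rho_\gamma$, composed with $X$, work for $D$.

From $(1-\nabla\xi)u=\partial_t\xi-\Delta\xi+DX$ we get
$$u=\partial_t\xi+O(\rho^{\sigma-q+1}w),\qquad|u|\lesssim\rho^{\sigma-q-1/8}w,\qquad|DW|_*\lesssim\rho^{-q-1/8}w.\tag{5.2}$$
Solving the $z_i$-equation for $\Phi z_{i+1}$ gives $|z_{i+1}|\lesssim\rho^{\sigma-q+15/8}$ for $i\ge1$. Hence $\sum|z_i||z_{i+1}|\lesssim\rho^{-K}$. All nodes are $O(\rho^{-O(1)})$. Therefore
$$D\Phi=-z_1\cdot u+O(\rho^{-K}),\qquad|z_1\cdot u|\lesssim\rho^{-K-5/4}w^2,\qquad D\Psi=\Phi+O(\rho^{-k}).\tag{5.3}$$

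Call $f$ *tame* if $|\nabla^if|\lesssim\rho^{-C(i)}$ for every $i$, where $C(i)$ may depend on $n$. *Apart from the four switch variables, all unknowns and their first time derivatives are tame, and so is $\nabla p$.* This is interior regularity on cylinders of radius a power of $\rho$, as follows.

First derivatives are bounded by (B1) and (B2), or by the scalar parabolic equations for the remaining unknowns. The $u$-equation gives $\|\nabla p\|_{L^2}\lesssim\|\rho^{-2K}\|_{L^2}\lesssim1$ and
$$\Delta p=\operatorname{div}\big(\Phi z_1+(A'W)_u\big)-\operatorname{tr}(\nabla u)^2.$$
Polynomial $C^i$ bounds on the unknowns thus give $C^{i-1,1/2}$ bounds on $\nabla p$. Heat estimates then give $C^{i,1/2}$ bounds, and next $C^{i+1}$ bounds, on the unknowns. The equations give the time derivatives.

### 5.2. Three linear estimates

Cylinders are backward in time and are taken in the coordinates $X$.

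**Lemma 5.2.** *Let $f$ and $\partial_tf$ be tame, and let $\phi(t)$ be real. At the top centre of a cylinder of radius $r\in[\rho^2,\sqrt\rho/10]$,*
$$r|\nabla f|+\rho^{1/100}r^2|\nabla^2f|\lesssim\sup\big(|f|+r^2|Df-\mathrm i\phi'f|\big).$$
*If the cylinder meets $t=-T$, add the supremum of $r|\nabla f|+r^2|\nabla^2f|$ at that time.*

*Proof.* By (5.1), the interior $W^{2,1}_p$ estimate applies to $e^{-\mathrm i\phi}f$ for any fixed $p$. For large $p$ it bounds the gradient. For the Hessian, interpolate its $L^p$ bound with its polynomial space-time Lipschitz bound, and take $p$ large. ∎

In all our applications the initial terms obey the asserted bounds. From (5.3) we obtain
$$\frac{|\nabla^2\Phi|}\Phi+\frac{|\nabla^2\Psi|}\Psi\lesssim\rho^{-3/2},\qquad\frac{|\partial_t\Phi|}\Phi+\frac{|\partial_t\Psi|}\Psi\lesssim\rho^{\sigma-q-1}.\tag{5.4}$$

**Lemma 5.3.** *Suppose $Df=-\mathcal Vf+f_0$ on $\{|X-X_0|\le r\}\times[t-s,t]$, where $\operatorname{Re}\mathcal V\ge\mathcal V_0\ge0$ and $\mathcal V_0$ depends only on time. For every fixed $i$,*
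$$|f(X_0,t)|\lesssim\big(e^{-\int\mathcal V_0}+(s/r^2)^i\big)\sup|f|+s\sup|f_0|.$$
*If the interval is cut off at $-T$, the exponential term may be replaced by $\sup|f(-T)|$.*

*Proof.* Apply the maximum principle to $|f|$. The lateral boundary is handled by the supersolution $r^{-2i}\big(|X-X_0|^2+C(t'-t+s)\big)^i$. ∎

**Lemma 5.4.** *Let $\mathsf A$ be a matrix with $\kappa^{-1}S^{-1}\mathsf AS=\mathsf M(\vartheta(x,t))$. Here $\mathsf M$ is a smooth Hurwitz family, independent of $n$, on a compact parameter set. Assume $|\partial_t\vartheta|+|\nabla\vartheta|+|\nabla^2\vartheta|\lesssim\rho^{-O(1)}$. Let $\omega=1$, or $\omega=\rho^\gamma w$ with $|\gamma|\le2q$. Suppose*
$$HY=\mathsf AY+f+\operatorname{div}g,\qquad|f|_*\le\alpha\kappa\omega,\quad|g|_*\le\alpha'\kappa^{1/2}\omega,\quad|Y(-T)|_*\le\alpha\omega.$$
*Then $|Y|_*\le(C_0\alpha+O(\alpha'))\,\omega$.*

*Proof.* First let $g=0$. Let $\mathsf P>0$ solve $\mathsf M^{\mathsf T}\mathsf P+\mathsf P\mathsf M=-1$. Put $\mathsf N=\omega^{-2}S^{-1}\mathsf PS^{-1}$ and $\mathcal E=Y\cdot\mathsf NY$. Then
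$$H\mathcal E=2Y\cdot\mathsf N(\mathsf AY+f)+Y\cdot(H\mathsf N)Y-4\partial_iY\cdot(\partial_i\mathsf N)Y-2\partial_iY\cdot\mathsf N\partial_iY.$$
The last three terms total at most $\rho^{-O(1)}\mathcal E$, which is much less than $\kappa\mathcal E$. So $H\mathcal E\le\kappa(C_0\alpha^2-\mathcal E/C_0)$, and the maximum principle applies.

In general, solve $HY_1=\mathsf AY_1+g$ with zero data. Then $|Y_1|_*\lesssim\alpha'\kappa^{-1/2}\omega$. The heat gradient estimate at scale $\kappa^{-1/2}$ gives $|\nabla Y_1|_*\lesssim\alpha'\omega$. Apply the first case to $Y-\operatorname{div}Y_1$, whose forcing is $f-\nabla\mathsf A\cdot Y_1$. ∎

## 6. The controller runs its program

### 6.1. Improving (B3)

By (B2) and (B3),
$$D\mathbf s=\mathcal R-\lambda\mathbf s+O(\rho^N).\tag{6.1}$$
All damping coefficients in (4.1) are nonnegative for both signs of $\tau$. So $|c|,|o_i|\le2$. The sources for $\chi$ and $Z_i$ are then bounded by a power of $\rho$ that does not depend on $C_1$. The barriers $\rho_\gamma$ improve the bound on $\mathbf s$, once $C_1$ is fixed large enough.

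By Lemma 5.2 and the chain rule, $|D\mathcal R|+|\mathcal R|+|\mathbf s|\lesssim\rho^{-C_2}$, with $C_2$ independent of $B$. By (B3), the total output of the controller paths differs from (4.2) by a bounded amount. Hence
$$(D+\lambda+\Gamma\varpi^{-B}\mathfrak a)(\mathbf r-\mathcal R)=O(\rho^{-C_2}).$$
Choose $B$ so that $\varpi^{-B}\mathfrak a\gtrsim\rho^{-C_2-N-2}$. The barrier $\rho^{N+1}$ then improves the second bound in (B3).

Lemma 5.2 now bounds $\nabla$, $\nabla^2$ and $\partial_t$ of all multipliers by $\rho^{-O(1)}$. The principal matrix for $\mathbf y$ is triangular with diagonal $-\Psi$. The difference $\mathbf y-\mathbf y^*$ is forced by $-D\mathbf y^*$, the reverse terms, $-\lambda\mathbf y$ and $-\operatorname{div}(u\otimes(\mathbf y-\mathbf y^*))$. So Lemma 5.4 applies with $|f|_*+|g|_*\lesssim\rho^{-O(1)}$.

Its proof works equally for $\omega=\rho^{k/3}$, since it only uses bounds on the logarithmic derivatives of $\omega$. With this weight we get $|\mathbf y-\mathbf y^*|_*\lesssim\rho^{k/3}$. This improves (B3).

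### 6.2. The oscillators are synchronized

For $t\le t_2$ and $1\le l\le j-2$ we have $0\le R\le1/\tau$ and
$$|R^l-\tau^{-l}|\lesssim\rho^{3j}\tau^{-l-2}\lesssim1+(\rho^2/\tau)^j\lesssim\theta^{-j}.$$

**Lemma 6.1.** *Let $f$ be $c$ or one of the $o_i$. Let $\Omega$ be $1+(\rho^2/\tau)^j$ or $\theta^{-j}$. Suppose $|Df-\mathrm i\tau^{-l}f|\lesssim\Omega$ up to some time not exceeding $t_2$. Then, in the coordinates $X$, the function $\tilde f=f\exp(-\mathrm i\int_{-T}^t\tau^{-l})$ satisfies*
$$|H\tilde f|\lesssim\Omega,\qquad|\tilde f-1|+|\nabla\tilde f|\lesssim\varepsilon\Omega.$$

*Proof.* Lemma 5.2 with $r=\sqrt\rho/10$ gives $|\nabla f|+|\nabla^2f|\lesssim\rho^{-2}\Omega$. So $|H\tilde f|\lesssim\Omega$ by (5.1). By (3.1) and $\tau(t-s)\asymp\tau(t)+s$, we have $e^{s\Delta}\Omega(t-s)^2\lesssim\Omega(t)^2$. Now use Duhamel's formula and (3.2). ∎

In particular, where $t\le t_2$ and $\tau\gtrsim\rho^2$,
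$$\tilde o_i=1+O(\varepsilon),\qquad|\nabla\tilde o_i|+|H\tilde o_i|\lesssim1.\tag{6.2}$$

### 6.3. The search

Work in the same region, with $\tau\le T/2$. Define
$$Z_i^*=\sum_{l\ge0}\frac{\tau^a(1-\tau^2)^l\,\hat o_0^{\,l}}{\tau^a+2\mathrm i(l-\eta_i)}.$$
By (6.1) and (6.2),
$$D\hat o_0=2\mathrm iR^{q_0}\hat o_0+O(1),\quad|\nabla\hat o_0|\lesssim1,\quad|D\eta_i|\lesssim\tau^{-q_d-1},\quad|\nabla\eta_i|\lesssim\tau^{-1}.$$
Differentiate termwise, using $\sum(1+l)^2(1-\tau^2)^l\lesssim\tau^{-6}$. This shows that $Z_i^*$ solves the $Z_i$-equation up to $O(\tau^{-q_d-2a-8})$. The damping in that equation is $\asymp\tau^{a-q_0}$. Lemma 5.3 with $r=\tau$ and $s=\tau^{q_0-a-1}$ gives $Z_i=Z_i^*+O(\tau^3)$. Consequently:

* if $\operatorname{dist}(\eta_i,\mathbb Z)\ge\tau^{a-3}$, then $|Z_i|\lesssim\tau$;
* if $\operatorname{dist}(\eta_i,\mathbb Z)\le\tau^a$, then $|Z_i|\ge1/4$.

For the second claim, note that $0\le\eta_i\le1/\tau$. So one term of the series has modulus at least $1/3$, while the others total $O(\tau^{a-2})$.

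**No signal before $t_1$.** We claim that $\mathcal G_2\lesssim1$ when $t\le t_1$ and $\tau\ge\rho^2$. It suffices to show that $\Pi\gtrsim\tau^2$, or that $|Z_i|\lesssim\tau$ for some $i$.

If $1/\tau\le m/2$, then $\Pi\ge1/4$. Otherwise we may assume that each $\eta_i$ is within $\tau^{a-3}$ of an integer $\nu_i\ge0$. By the definition of $t_1$, the point $\nu$ is not a witness. If $\nu_1\ne m$, then $|\eta_1/m-1|\ge1/2m\ge\tau/4$. If $\mathcal P(\nu)\ne0$, then $|\mathcal P(\eta)|\ge1/2$. This proves the claim.

Where $\tau\le\rho^2$ we have $\mathcal G_2\le\tau^{-b}\le\theta^{-2b}$. Also $\mathcal G_1\lesssim\theta^{-j}$. Put $\dot c=\mathrm iR^qc$. Lemma 6.1 gives, for $t\le t_1$,
$$Dc=\dot c+O(\theta^{-j}),\qquad\big||c|^2-1\big|+|\nabla c|\lesssim\varepsilon\theta^{-j},\qquad\theta^{2j}(|\dot c|+|\nabla\dot c|)\lesssim\rho^{-q}.\tag{6.3}$$

**A witness stops the oscillation.** We claim that
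$$|c|\lesssim\rho^N\qquad\text{wherever }\tau\le2\rho^{1+3/j}\text{ or }t\ge t_2.\tag{6.4}$$
If $t\le t_2$ and $\tau\le2\rho^{1+3/j}$, then $\mathcal G_1\gtrsim\rho^{-3}$ nearby. Apply Lemma 5.3 with $r=\rho^{3/4}$ and $s=\rho^2$.

Now let $m\in\mathcal S$, and let $\nu$ be a witness with $\max\nu_i=m_*$. Consider a point at time $t_2$ with $\tau\ge\rho^2$, and write $\tau_*=\tau(t_2)$. On the cylinder of radius $r=\tau_*^{a+3}$ at this point, (6.2) shows that $\tilde o_i$ is constant up to $O(r)$. Thus
$$\eta_i=\frac{1+\cos\phi_i(t)}{2\tau_*}+O(\tau_*^{a+2}),\qquad\phi_i'\asymp\tau_*^{-q_i}.$$

Let $I_0$ be the final time interval of length $\tau_*^{2a+7}=\tau_*r^2$. Choose nested intervals $I_i\subset I_{i-1}$ of length $\tau_*^{q_i+a+2}$ on which $|\eta_i-\nu_i|\lesssim\tau_*^{a+1}$. This is possible because $\nu_i\le1/\tau_*$ and $|I_{i-1}|\ge\tau_*^{q_i-1}$, so that $\phi_i$ makes many full turns in $I_{i-1}$.

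During $I_d$ we have $\Pi\le\tau^3$ and $|Z_i|\ge1/4$ throughout the ball. So $\mathcal G_2\gtrsim\tau_*^{-b}$ there, and $\tau_*^{-b}|I_d|=\tau_*^{-2}$. Lemma 5.3 on $I_0$ proves (6.4) at time $t_2$. For later times, a multiple of $(h+\tau_*+C(t-t_2))^N$ is a barrier. This proves (6.4).

### 6.4. The signal sent to the loop

**Lemma 6.2.** *Everywhere,*
$$|\chi|\lesssim w,\qquad|\nabla\chi|+|\nabla^2\chi|\lesssim\rho^{-11}w,\qquad|\partial_t\chi|\lesssim\rho^{-q-1/100}w.$$
*For $t\le t_1$, moreover, $|\partial_t\chi-\Theta^{-E}\dot c|\lesssim\rho^{1-q}$.*

*Proof.* We have $|\hat c|\lesssim1$. For $t\le t_2$ this holds because $\Theta\asymp1$, and afterwards it follows from (6.4). So $|\chi|\lesssim1$ by the maximum principle. Call a point *active* if $\tau\ge\rho^{1+3/j}$ and $t\le t_2+\rho^3$.

At an inactive point, (6.4) holds on the cylinder of radius $2\rho^2$. Lemma 5.3 with $r=\rho^4$ and $s=\rho^9$ gives $|\chi|\lesssim\rho^{N-14}$ on the cylinder of radius $\rho^2$. Since $|R|^q\lesssim\rho^{-2jq}$, it follows that $|D\chi|+|\dot c|\lesssim\rho^{N/2}$ there. Lemma 5.2 gives all the claims.

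At an active point, $w\asymp1$ and $R^q\le\rho^{-q-1/100}$. On the cylinder of radius $\rho^2$ we have $|D\chi-\mathrm i\tau^{-q}\chi|\lesssim\rho^{-10}$. Lemma 5.2 gives the spatial bounds. With (5.2) it also gives
$$\partial_t\chi=\mathrm iR^q\chi+O(\rho^{1-q}).$$
For $t\le t_1$, (6.3) gives $D\hat c=\mathrm iR^q\hat c+O(\rho^{-4})$ on this cylinder. Initially $\chi-\hat c=O(\rho^4)$. Lemma 5.3, applied to $\chi-\hat c$ with $r=\rho^4$ and $s=\rho^9$, yields
$$\chi=\hat c+O(\rho^4)=\Theta^{-E}c+O(\rho^4).\qquad∎$$

## 7. The fluid follows the command

The large dimension enters through the following consequence of (B1):
$$|S^{-1}(\nabla A)S|\le C_0n^{-1/4}\rho^{-1/2}\kappa.\tag{7.1}$$

**Lemma 7.1.** *Let $\omega=\rho^\gamma w$ with $-q-1\le\gamma\le0$. Suppose*
$$HY=AY-e_u\nabla\pi+f+\operatorname{div}g,\qquad\operatorname{div}Y_u=0,\qquad\operatorname{div}Y_\xi=\operatorname{div}G+r_0.$$
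*Assume that $f,g,G,Y(-T)$ are tame, that $|r_0|\le\alpha\rho^{\sigma-1/2}\omega$, and that*
$$\kappa^{-1}|f|_*,\quad\kappa^{-1/2}|g|_*,\quad\rho^{-\sigma}|G|,\quad|Y(-T)|_*\quad\text{are all }\lesssim\rho^{1/100}\omega.$$
*Then $|Y|_*\le(1+C_0\alpha)\omega$.*

*Proof.* Let $\mathcal N=\sup|Y|_*/\omega$. A superscript $\circ$ denotes the components other than $\xi,u$. The column $A_{\circ\xi}$ is constant. Solve
$$HU=A^\circ U+f^\circ+A_{\circ\xi}G+\operatorname{div}g^\circ,\qquad U(-T)=Y^\circ(-T).$$
By Lemmas 4.1 and 5.4, $|U|_*\lesssim\rho^{1/100}\omega$. By heat estimates, $\nabla U$ is polynomially bounded.

The componentwise divergence $r=\operatorname{div}(Y^\circ-U)$ has zero initial data and satisfies
$$Hr=A^\circ r+(\nabla A\cdot Y)^\circ-\nabla A^\circ\cdot U+A_{\circ\xi}r_0.$$
By (7.1) and Lemma 5.4,
$$|r|_*\le\mathcal N'\rho^{-1/2}\omega,\qquad\mathcal N'=C_0(n^{-1/4}\mathcal N+\alpha)+o(1),$$
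where $o(1)\to0$ as $\varepsilon\to0$.

Taking the divergence of the $u$-equation gives
$$\nabla\pi=Q(\Phi U_{z_1}+f_u)+\operatorname{div}Qg_u+\nabla\Delta^{-1}\big(\Phi r_{z_1}+\nabla\Phi\cdot(Y_{z_1}-U_{z_1})\big).$$
In the first two terms, the spare power $\rho^{1/100}$ absorbs the logarithm in Lemma 3.1(4). By Lemma 3.1(3), the last term is at most $C_0\mathcal N'\rho^{\sigma-2k}\omega$.

Now apply Lemma 5.4 to $Y$, treating the pressure as a forcing. This yields $\mathcal N\le C_0(n^{-1/4}\mathcal N+\alpha)+o(1)$. Since $C_0$ is independent of $n$, the term containing $\mathcal N$ can be absorbed. ∎

We apply the lemma to $W$ and its derivatives. Terms in which $\nabla\Phi$, or the transport term, carries more derivatives than we control go into $\operatorname{div}g$. Explicitly, for $Y=\partial W$ with $\partial\in\{1,\partial_i,\partial_i\partial_l,\partial_t\}$, take
$$g=-u\otimes\partial W-e_{z_1}(\partial\Phi)\operatorname{Id}.$$
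Then $|g|_*\lesssim\rho^{-O(1)}$, which is far below what the lemma requires. The terms $\partial(A'W)$ are negligible for the same reason.

**The divergence of $\xi$.** Along the leak path, write each node as its input minus its $D$-derivative, divided by $\Psi$. By (5.2), the output is $-\mu\xi+O(\rho^{k-O(1)})$. The error has second derivatives $O(\rho^{-O(1)})$. By interpolation, its gradient is $O(\rho^{k/2-O(1)})$. Hence
$$DX=\mu\xi+e,\qquad|\nabla e|\lesssim\rho^{\sigma-12}w.$$

Put $\iota=\log\det\nabla X=-\operatorname{div}\xi+O(|\nabla\xi|^2)$. Since $D\nabla X=\nabla DX-\nabla X\nabla u$ and $\operatorname{div}u=0$,
$$D\iota=\operatorname{tr}\big((\nabla X)^{-1}\nabla DX\big)+O(|\nabla^2\xi|^2).$$
With $\sigma=30$, (B2) turns this into
$$(D+\mu)\iota=\nabla\mu\cdot\xi+O(\rho^{\sigma-12}w).\tag{7.2}$$

Take $\omega=\rho^{-1/16}w$ and $\mathcal N=\sup|W|_*/\omega$. We have $\mu\asymp\rho^{-12}$ and $|\nabla\log\mu|\le C_0n^{-1/4}\rho^{-1/2}$. Initially $\iota=O(\rho^{2\sigma-1})$. The barrier $\rho^{\sigma-1/2}\omega$ therefore gives
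$$|\iota|+|\operatorname{div}\xi|\le\big(C_0n^{-1/4}\mathcal N+o(1)\big)\rho^{\sigma-1/2}\omega.\tag{7.3}$$

**The bound on $W$.** For $Y=W$ we have $|f|_*\lesssim\kappa w$. Take $G=0$ and $r_0=\operatorname{div}\xi$. Lemma 7.1 and (7.3) give $\mathcal N\le3$ for large $n$. Then (7.2), (7.3) and Lemma 5.2 with $r=\rho^2$ give
$$|\operatorname{div}\xi|\lesssim\rho^{\sigma-1}w,\qquad|\nabla\operatorname{div}\xi|\lesssim\rho^{\sigma-11}w.$$

**The derivatives.** Apart from the negligible terms,
$$f=[\partial,A]W+\partial(\mathbf f[\chi])-[\partial,u\cdot\nabla]W.$$
Use (5.4), (B2) and Lemma 6.2. In the last commutator, a derivative of $u$ is at most $\kappa\rho^\sigma$ times the corresponding bound in (B2). With $r_0=0$, Lemma 7.1 gives:

| $Y$ | size of $f$ in the $*$-norm | $G$ | resulting $\omega$ |
|---|---|---|---|
| $\partial_iW$ | $\kappa\rho^{-11}w$ | $e_i\operatorname{div}\xi$ | $\rho^{-23/2}w$ |
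| $\partial_i\partial_lW$ | $\kappa\rho^{-25/2}w$ | $e_i\partial_l\operatorname{div}\xi$ | $\rho^{-13}w$ |
| $\partial_tW$ | $\kappa\rho^{-q-1/100}w$ | $\Delta\xi-u\cdot\nabla\xi-DX$ | $\rho^{-q-1/16}w$ |

This improves (B2).

**Tracking.** For $t\le t_1$ we also have
$$|\partial_tW-W^*[\dot c]|_*\lesssim\rho^{-q+1/4}.\tag{7.4}$$
To prove this, take $Y=\partial_tW-W^*[\dot c]$ and $\pi=\partial_tp-p[\dot c]$, with $g$ and $G$ as for $\partial_tW$. By (4.4),
$$\begin{aligned}f={}&(\partial_tA)W+\partial_t(A'W)-\partial_tu\cdot\nabla W-HW^*[\dot c]\\&+\mathbf f[\partial_t\chi-\Theta^{-E}\dot c]+e_u\big(F[\dot c]-\nabla(p[\dot c])\big).\end{aligned}$$
Each term has $*$-norm $O(\kappa\rho^{-q+1/2})$. For the first line, use the bounds above and $|HW^*[\dot c]|_*\lesssim\rho^{-O(1)}$. For the second line, use Lemma 6.2 and (6.3).

Next, $r_0=-\operatorname{div}(\Xi[\dot c])=O(\rho^{\sigma-q})$ by (6.3). The initial bound is (4.5). So Lemma 7.1 gives (7.4).

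## 8. The oscillation replenishes the power supply

Let $t\le t_1$. By (5.2), (6.3) and (7.4), both $u$ and $D(\Xi[c])$ equal
$$\Xi[\dot c]+O(\rho^{\sigma-q+1/4}).$$
Likewise, both $Dz_1$ and $D(F[c]/\Phi)$ equal
$$F[\dot c]/\Phi+O(\rho^{\sigma-k+1-q+1/4}).$$

We remove the oscillating part of $z_1\cdot u$ with the corrector
$$\Upsilon=\Big(z_1-\frac{F[c]}{2\Phi}\Big)\cdot\Xi[c],\qquad|\Upsilon|+|\nabla\Upsilon|\lesssim\rho^{-K+40}.$$
Since $2\sigma-k+1-q=-K-1$, the product rule and (5.3) give
$$D(\Phi+\Upsilon)=\frac{F[\dot c]\cdot\Xi[c]-F[c]\cdot\Xi[\dot c]}{2\Phi}+O(\rho^{-K-7/8}).$$
The numerator is exactly $R^q|c|^2(F_2\cdot\Xi_1-F_1\cdot\Xi_2)$. By (3.3) and (6.3), it equals $2P$ up to $C_0n^{-1}\rho^{-2K-1}$.

Write $\hat\Phi$ for $\Phi+\Upsilon$ in the coordinates $X$. By (5.1) and Lemma 5.2,
$$\Big|\Big(H+\frac P{\hat\Phi\bar\Phi}\Big)(\hat\Phi-\bar\Phi)\Big|\le C_0n^{-1}\rho^{-K-1}.$$
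The potential is nonnegative and at most $C_0/\rho$, and the initial difference is negligible. The maximum principle, followed by Lemma 3.1(2), gives
$$|\hat\Phi-\bar\Phi|+\rho^{1/2}|\nabla(\hat\Phi-\bar\Phi)|\le C_0n^{-1}\rho^{-K}.\tag{8.1}$$

For $t\ge t_1$, drop the corrector. Since $t_2-t_1\lesssim\rho^2$, we have $w\lesssim(\rho^2/(t-t_1))^{1/3}$. So (5.3) gives
$$|H(\hat\Phi-\bar\Phi)|\lesssim\rho^{-K-7/12}(t-t_1)^{-1/3}.$$
Use (3.1), (3.2) and $t-t_1\le8\rho$. The Duhamel integral of this source is $O(\rho^{-K+1/12})$, and its gradient is $O(\rho^{-K-5/12})$. By (3.1), the error present at time $t_1$ propagates with a factor $C_0$. So (8.1) holds at all times, with a new $C_0$.

By (5.3), (5.4) and (8.1), $|H(\Psi-\bar\Psi)|\le C_0n^{-1}\rho^{-K}$ in the coordinates $X$. Lemma 3.1(2) gives the analogue of (8.1) for $\Psi$. For large $n$, Lemma 3.2 now strictly improves the bounds on $\Phi$ and $\Psi$ in (B1).

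Finally, $(D+\lambda)\Phi'=\zeta\Phi$ and $0\le\zeta\le1$ give $|\Phi'|\lesssim\rho^{-k}$. This proves Proposition 5.1. ∎

## 9. Proof of the theorem

Lift the solution by Proposition 2.1, and translate time by $T$. Smooth solutions of (NS) are unique, so the lift is the solution with datum $v_0+v_1/m$. Let $\Sigma=\{x=0\}$.

**Part (b).** If $m\notin\mathcal S$, then $I=[-T,0)$ and $\rho\asymp|t|+\operatorname{dist}(\cdot,\Sigma)^2$. By (B1), $\Phi\asymp\rho^{-K}$. Once $\varkappa$ is fixed, all other components are $O(\rho^{-K})$. This proves (b).

**Part (a).** Let $m\in\mathcal S$. The solution reaches time $t_3$. We show that the switch then disables the amplifiers.

From now on $\varepsilon$ is fixed, and we omit the four switch variables. By tameness, the states at time $t_3$ are bounded in every $C^i$, uniformly in $m$ and $\varkappa$. Put
$$\phi(t)=\int_{t_3}^t\zeta,\qquad\tilde\Phi=e^{-\mathrm i\phi}(\Phi+\mathrm i\Phi').$$
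This substitution removes the terms $-\zeta\Phi'$ and $\zeta\Phi$. In the resulting system, $\varkappa$ appears only through factors $e^{\pm\mathrm i\phi}$. Exactly one such factor multiplies each remaining term that comes from $M_\Phi$, from the link $\Phi\to\Psi$, from $\nabla\Phi$, or from $\operatorname{div}z_1$. Call the system with these terms deleted the *averaged system*.

We use the standard bounds, uniform for $\varepsilon\le1$,
$$\|e^{s\Delta}(1-Q)\|_{L^\infty\to L^\infty}+\|e^{s\Delta}(1-Q)\operatorname{div}\|_{L^\infty\to L^\infty}\le C(n)(1+s^{-1/2}),\tag{9.1}$$
which also hold without $1-Q$. For large $\lambda$, the integral of the right side against $e^{-(\lambda-1)s}$ is small. So Duhamel's formula gives a small-data threshold for global existence that is *independent of $\phi$*.

*The averaged solutions decay.* Every path contains a $\Phi$-step, and that step has been cut. Let $U$ consist of $u$, $\xi$ and the nodes still connected to them by links. These nodes are the initial segments of the paths leaving $u$ and $\xi$, together with the leak output. No multiplier acts on them, so
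$$DU=(L-\lambda)U-\Psi U_{\rm nodes}-e_u\nabla p.$$
At time $t_3$ we have $w\lesssim\rho^{2q}$. So $|U(t_3)|\le1$, by (B2) and (5.2).

Next, $(D+\lambda)\Psi$ is the sum of the squares of the nodes plus a linear form in the nodes with bounded coefficients. It is therefore bounded below by a constant independent of $\lambda$ and $\varepsilon$. Hence $\Psi\ge-1$ for large $\lambda$.

Apply (9.1) to $u$, and the maximum principle to the other components of $U$. This gives
$$\|U(t)\|_\infty\le2e^{-(\lambda-1)(t-t_3)}+C\int_0^{t-t_3}e^{-(\lambda-1)s}(1+s^{-1/2})\big(\|U\|_\infty+\|U\|_\infty^2\big)(t-s)\,ds,$$
with $C$ independent of $\lambda$ and $\varepsilon$. For large $\lambda$, it follows that $U$ decays exponentially.

Let $v'$ denote all components except $u$. The remaining quadratic terms do not involve $u$, apart from transport, and they conserve $|v'|^2$ pointwise. So
$$D|v'|^2\le-|v'|^2+C|u|^2.$$
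The averaged solution is therefore global and tends to zero. The same holds for any limit of our states at time $t_3$.

*Passing to large $\varkappa$.* Suppose there were $\varkappa_i\to\infty$ and $m_i\in\mathcal S$, $m_i\ge m_0$, whose solutions are not global. Translate each $t_3$ to time $0$, and pass to a subsequence along which the states at that time converge smoothly.

On any finite interval where these solutions are uniformly bounded, parabolic regularity makes them precompact in $C^0_tC^1_x$. By Lemma 4.2, every limit solves the averaged system. By uniqueness and a first-exit-time argument, the solutions exist on any given finite interval for large $i$, and they converge there uniformly to the averaged solution.

That solution eventually falls below half the small-data threshold. So the solutions are global for large $i$, a contradiction. Hence a single sufficiently large $\varkappa$ works for all $m\in\mathcal S$ with $m\ge m_0$. This proves (a). ∎
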